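\documentclass[11pt, reqno]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cN{\mathcal{N}}
\def\cT{\mathcal{T}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\newcommand{\indic}[1]{\mathbf{1}_{\{#1\}}}

\begin{document}

\title{Gaussian multiplicative chaos for an arbitrary reference measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a necessary and sufficient condition on a finite measure $\sigma$ for the Gaussian multiplicative chaos of a log-correlated field with respect to $\sigma$ to be nontrivial. For every $\sigma$ and every $\gamma>0$ the regularised measures converge in probability to a universal limit. Its expectation is the restriction of $\sigma$ to the set where an explicit series, built from the masses of small balls, converges. Under mild regularity assumptions on the covariance and the mollifier, and still none on $\sigma$ or $\gamma$, the convergence is almost sure.
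\end{abstract}

\section{Introduction}

Given a log-correlated Gaussian field $h$, a parameter $\gamma>0$ and a measure $\sigma$, Kahane's theory of multiplicative chaos \cite{Kahane} assigns a meaning to
\begin{equation}\label{goal}
\mu(dx)=e^{\gamma h(x)-\frac{\gamma^2}{2}\E(h(x)^2)}\sigma(dx)
\end{equation}
by regularising $h$ and passing to the limit. Kahane worked with martingale approximations. Convolution approximations were treated by Robert and Vargas \cite{RV} and, for the planar Gaussian free field, by Duplantier and Sheffield \cite{DS}. Berestycki \cite{Ber} gave an elementary proof that, if $\sigma$ has finite $d'$-energy for all $d'<d$ and $\gamma<\sqrt{2d}$, these approximations converge in probability and in $L^1$ to a limit which does not depend on the mollifier. Shamov \cite{Shamov} obtained convergence and uniqueness in an abstract setting, with uniform integrability as a hypothesis. See also \cite{JS}.

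These results leave open the question of which measures $\sigma$ give a nontrivial limit. For martingale approximations, Kahane \cite{Kahane87} showed that any measure splits into a regular part, on which the expected mass is preserved, and a singular part, which is killed. His theorem does not identify the two parts. Comparing the dimension of $\sigma$ with $\gamma^2/2$ identifies them only when these two numbers differ.

The closest work we know of is that of Barral and Jin \cite{BJ} on multiplicative cascades. They settle the points whose lower local dimension is not critical, as well as a class of ergodic measures of critical dimension. They also give a general sufficient condition for regularity and another for singularity, and ask when the gap between the two can be closed \cite[Theorem 2.1 and Remark 2.2(iii)]{BJ}. For percolation weights there is a complete answer in terms of capacity, due to Fan (see \cite[Section 2.2]{BJ}). In a different direction, Lacoin \cite{Lacoin} constructs the renormalised critical chaos for singular measures of full dimension, under an energy condition involving lower envelopes of the three-dimensional Bessel process.

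A second question is the mode of convergence. For the planar free field, Lebesgue measure and $\gamma<2$, almost sure convergence was proved along dyadic scales in \cite{DS}, and for a continuous parameter by Sheffield and Wang \cite{SW}. Both arguments rely on errors which are polynomially small in the scale, and so on being strictly subcritical.

\medskip The aim of this paper is to answer both questions with no assumption on $\sigma$ or $\gamma$. Throughout we keep the normalisation \eqref{goal}: we do not consider further renormalisations of the part which is killed.

\medskip\noindent\textbf{Assumptions: } The field and the mollifier are those of \cite{Ber}. Thus $D\subset\R^k$ is a bounded domain and
\begin{equation}\label{cov}
K(x,y)=\log(1/|x-y|)+g(x,y)
\end{equation}
is nonnegative definite, with $g$ continuous on $\bar D\times\bar D$. The centred Gaussian field $h$ has covariance $K$. It can be tested against measures of finite logarithmic energy, and is extended by zero outside $D$. We write $B(x,r)$ for the open ball. A \emph{mollifier} is a probability measure $\theta$ on $\bar B(0,1)$ such that
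\begin{equation}\label{theta}
\sup_{x\in B(0,5)}\int\big|\log|x-y|\big|\,\theta(dy)<\infty .
\end{equation}
Let $\theta_{x,\eps}$ be the image of $\theta$ under $z\mapsto x+\eps z$, and let $h_\eps(x)=(h,\theta_{x,\eps})$, in a jointly measurable version. Let $\sigma$ be \emph{any} finite Borel measure on $D$, let $\gamma>0$, and set
$$
\mu_\eps(dx)=e^{\gamma h_\eps(x)-\frac{\gamma^2}{2}\var h_\eps(x)}\sigma(dx).
$$

The criterion involves the function
\begin{equation}\label{bx}
b_x(t)=\frac1\gamma\log\frac1{\sigma(B(x,e^{-t}))}-\frac{\gamma t}{2}\ \in(-\infty,\infty],
\end{equation}
which measures how much lighter the balls around $x$ are than for a measure of dimension $\gamma^2/2$. For integers $m\ge1$ and $i\ge0$ let $I_{m,i}=[e^{i/m},e^{(i+1)/m})$. For $b:[1,\infty)\to(-\infty,\infty]$ put
$$
N_m(b)=\#\big\{i\ge0:\ b(t)<\sqrt{mt}\ \text{ for some }t\in I_{m,i}\big\}\in[0,\infty].
$$
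The set of \emph{regular points} is
\begin{equation}\label{R}
R=\Big\{x\in D:\ \sum_{m\ge1}N_m(b_x)\,\frac{e^{-m/2}}{\sqrt m}<\infty\Big\}.
\end{equation}
It depends only on $\sigma$ and $\gamma$. It is a Borel set because $x\mapsto\sigma(B(x,r))$ is lower semicontinuous. We will see that $x\in R$ exactly when a standard Brownian motion eventually stays below $b_x$.

\begin{thm}\label{T:main}
There is a random finite measure $\mu$ on $D$, which does not depend on $\theta$, such that $\mu_\eps\to\mu$ in probability for the topology of weak convergence on $D$. For every Borel set $S\subset D$ we have $\mu_\eps(S)\to\mu(S)$ in probability, and
\begin{equation}\label{mean}
\E(\mu(S))=\sigma(S\cap R).
\end{equation}
The convergence holds in $L^1(\P)$ if and only if $\sigma(S\setminus R)=0$. Moreover $\mu(S)=0$ almost surely if $\sigma(S\cap R)=0$, and $\mu(S)>0$ almost surely otherwise.
\end{thm}

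Under the hypotheses of \cite{Ber}, for $\gamma^2/2<d'<d$ and $\sigma$-almost every $x$ we have $\sigma(B(x,r))\le C(x)r^{d'}$. Then $b_x$ grows at least linearly and $x\in R$, so Theorem \ref{T:main} contains the main theorem of \cite{Ber}. The true threshold is much finer. For instance, suppose that for $\sigma$-almost every $x$, as $r\to0$,
\begin{equation}\label{LIL}
\sigma(B(x,r))\asymp r^{\gamma^2/2}\exp\Big(-\lambda\gamma\sqrt{2\log(1/r)\log\log\log(1/r)}\Big).
\end{equation}
Such a measure has dimension exactly $\gamma^2/2$ whatever the value of $\lambda$, and its chaos is nontrivial if and only if $\lambda>1$ (Remark \ref{R:ex}). In contrast with percolation weights, there is no kernel for which finite energy is equivalent to nontriviality (Remark \ref{R:energy}).

\begin{thm}\label{T:as}
Assume in addition that $g\in H^s_{\mathrm{loc}}(D\times D)$ for some $s>k$, and that for some $a,C>0$,
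\begin{equation}\label{frostman}
\theta(B(x,r))\le Cr^a\qquad(x\in\R^k,\ r>0).
\end{equation}
Then $h_\eps(x)$ has a version which is continuous on $\{(x,\eps):x\in D,\ 0<\eps<\dist(x,\partial D)\}$. For this version, and for every $\sigma$ and $\gamma$, we have $\mu_\eps(S)\to\mu(S)$ almost surely as $\eps\to0$, for each Borel set $S$ with $\bar S\subset D$. Furthermore, almost surely, $\int f\,d\mu_\eps\to\int f\,d\mu$ for all $f\in C_c(D)$.
\end{thm}

Here $\eps$ tends to zero through all real values. Condition \eqref{frostman} holds for circle averages and for densities in $L^p$, $p>1$. The planar free field is covered, since its function $g$ is smooth on relatively compact subdomains.

\section{Main idea}

Let $W$ be a standard Brownian motion and $\ell=\log2$. If we bias the law of the field by the density of the chaos at $x$, then the field at $x$ and scale $e^{-t}$ behaves like $W_t+\gamma t$. The mass of $B(x,2^{-n})$ should therefore be about
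\begin{equation}\label{An}
A_n(x)=\sigma(B(x,2^{-n}))\,e^{\gamma W_{n\ell}+\gamma^2n\ell/2}=e^{\gamma(W_{n\ell}-b_x(n\ell))}.
\end{equation}
For cascades, the size-biasing method \cite{KP,WW,Lyons,BK} shows that the chaos is degenerate if $\sup_nA_n=\infty$ and uniformly integrable if $\sum_nA_n<\infty$. These are the two conditions of \cite[Theorem 2.1]{BJ}. Our main observation is that for Gaussian weights there is no gap between them, however irregular $b_x$ may be. Indeed, adding $\pm t^{1/3}$ to $W_t$ for large $t$ does not change its null sets. So either $A_n$ decays like a stretched exponential, or it exceeds every power of $n$ infinitely often. This margin also absorbs the errors made in passing from a tree to Euclidean space.

Kahane's convexity inequality then transfers both conclusions to $h_\eps$. It also gives convergence and uniqueness in a single step. For this we absorb the discrepancy between two covariances into an independent field of short range, a device which goes back to \cite{RV,JS}. (That step could also be deduced from \cite{Shamov}.)

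For Theorem \ref{T:as} no rate of convergence is available. Instead we compare $\mu_\eps$ with a martingale approximation, and bound the sum over all scales of the squared differences by a weighted version of the quadratic variation of that martingale. The quadratic variation is finite simply because the martingale is nonnegative.

\medskip We end this section with some notation and two standard tools. Let $\cD_n$ be the set of half-open dyadic cubes of side $2^{-n}$, and let $Q_n(x)$ be the one containing $x$. Constants $c,C>0$ may change from line to line. For a finite measure $\nu$ on a measurable space, and a jointly measurable centred Gaussian field $Y$ of bounded variance on that space, write
$$
\nu[Y]=\int e^{\gamma Y(x)-\frac{\gamma^2}{2}\var Y(x)}\nu(dx).
$$
Kahane's inequality \cite{Kahane} states that if $\cov(Y(x),Y(y))\le\cov(Y'(x),Y'(y))$ for all $x,y$, then
\begin{equation}\label{kahane}
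\E\,\Phi(\nu[Y])\le\E\,\Phi(\nu[Y'])\qquad\text{for all convex Lipschitz }\Phi:[0,\infty)\to\R.
\end{equation}
No continuity of the fields is needed: the general case follows from that of finitely supported $\nu$ by taking the empirical measure of an independent i.i.d.\ sample from $\nu$. Note that adding a constant $\tau$ to the covariance amounts to multiplying $\nu[Y]$ by an independent variable $L_\tau=e^{\gamma\sqrt\tau\cN-\gamma^2\tau/2}$, where $\cN$ is standard normal.

The second tool is the covariance estimate of \cite{Ber}, whose proof we recall.

\begin{lemma}\label{L:cov}
Let $F\subset D$ be compact, and let $h_\eps,h'_\delta$ be defined from mollifiers $\theta,\theta'$. There is a constant $C_0$ such that for $x,y\in F$ and $\eps,\delta<\dist(F,\partial D)$,
$$
\big|\cov(h_\eps(x),h'_\delta(y))+\log(|x-y|\vee\eps\vee\delta)\big|\le C_0 .
$$
For each $\eta>0$, the covariance tends to $K(x,y)$ as $\eps,\delta\to0$, uniformly over $x,y\in F$ with $|x-y|\ge\eta$.
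\end{lemma}

\begin{proof}
The covariance equals $\iint K(z,w)\theta_{x,\eps}(dz)\theta'_{y,\delta}(dw)$, so the second claim follows from the continuity of $K$ off the diagonal. For the first, assume that $\eps\le\delta$. We always have $|z-w|\le3(|x-y|\vee\delta)$, which gives the lower bound. If $|x-y|\ge3\delta$ then $|z-w|\ge|x-y|/3$. If not, then $|z-y|\le4\delta$, and \eqref{theta} gives $\int\log(1/|z-w|)\theta'_{y,\delta}(dw)\le\log(1/\delta)+C$. In both cases the upper bound follows.
\end{proof}

\section{Regular points}

The goal of this section is the following dichotomy for the variables \eqref{An}.

\begin{prop}\label{P:dich}
If $x\in R$ then almost surely $A_n(x)\le e^{-\gamma(n\ell)^{1/3}}$ for all large $n$. If $x\notin R$ then almost surely $A_n(x)\ge n^2$ for infinitely many $n$.
\end{prop}

Kolmogorov's test for upper functions \cite{IM} requires $b(t)/\sqrt t$ to be monotone, which fails for $b_x$ in general. We need a version without this assumption. The method is classical; see \cite{EG} for a criterion in terms of heat capacity, and \cite{KLM} for the use of covering numbers in tests of this kind.

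\begin{lemma}[Upper functions]\label{L:test}
Let $b:[1,\infty)\to(-\infty,\infty]$ be any function and let $p_m=m^{-1/2}e^{-m/2}$. If $\sum_mN_m(b)p_m<\infty$, then almost surely $W_t<b(t)$ for all large $t$. Otherwise, almost surely $W_t\ge b(t)$ for an unbounded set of $t$.
\end{lemma}

\begin{proof}
Let $\cT$ be the set of pairs $(m,i)$ such that $i$ is counted in $N_m(b)$.

Suppose that the series converges. For $m\ge2$, let $E_{m,i}$ be the event that $W_t\ge\sqrt{(m-1)t}$ for some $t\in I_{m,i}$. Since $(m-1)e^{-1/m}\ge m-2$, the reflection principle gives $\P(E_{m,i})\le2\P(\cN\ge\sqrt{m-2})\le Cp_m$. Hence almost surely only finitely many of the $E_{m,i}$ with $(m,i)\in\cT$ occur. Now suppose that $W_t\ge b(t)$. Let $m\ge1$ be minimal with $b(t)<\sqrt{mt}$, and let $i$ be such that $t\in I_{m,i}$. Then $(m,i)\in\cT$, and either $m=1$ or $E_{m,i}$ occurs. As $N_1(b)<\infty$, all such $t$ lie in a finite union of bounded intervals.

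Suppose now that the series diverges. For $(m,i)\in\cT$ choose $t_{m,i}\in I_{m,i}$ with $b(t_{m,i})<\sqrt{mt_{m,i}}$, and set
$$
U_{m,i}=W_{t_{m,i}}/\sqrt{t_{m,i}},\qquad F_{m,i}=\{\sqrt m\le U_{m,i}\le\sqrt m+1\}.
$$
Then $cp_m\le\P(F_{m,i})\le Cp_m$. Take $(m,i)$ and $(m',i')$ in $\cT$ with $m'=m+j$, $j\ge0$. The correlation of $U_{m,i}$ and $U_{m',i'}$ is $\rho=e^{-u/2}$, where $u=|\log t_{m,i}-\log t_{m',i'}|$.

If $\rho\le1/(2m')$, then on the relevant rectangle the ratio of their joint density at $(y,y')$ to the product of the marginal densities is at most $(1-\rho^2)^{-1/2}e^{\rho yy'/(1-\rho^2)}\le C$. So in this case
\begin{equation}\label{far}
\P(F_{m,i}\cap F_{m',i'})\le C\,\P(F_{m,i})\P(F_{m',i'}).
\end{equation}
If $\rho>1/(2m')$, that is $u<2\log(2m')$, we use that $U_{m,i}+U_{m',i'}\ge\sqrt m+\sqrt{m'}$ on the intersection. This sum has variance $2(1+\rho)$, and
$$
\frac{(\sqrt m+\sqrt{m'})^2}{2(1+\rho)}\ge\frac{4m+j}{2(1+\rho)}\ge m+\frac{m(1-\rho)}2+\frac j4 .
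$$
Hence $\P(F_{m,i}\cap F_{m',i'})\le p_m\,e^{-j/8}e^{-cm(u\wedge1)}$. Recall that $\log t_{m',i'}\in[i'/m',(i'+1)/m')$, and note that $m'\le m(1+j)$. For fixed $m,i,j$, the sum of $e^{-cm(u\wedge1)}$ over the indices $i'$ in this second case is therefore at most
$$
C\big(1+m'/m+m'\log(2m')e^{-cm}\big)\le C(1+j)^2 .
$$
Summing over $j$, the second case contributes at most $Cp_m$ for each $(m,i)$.

Let $\cT_0\subset\cT$ be finite, and let $V$ be the number of events $F_{m,i}$ with $(m,i)\in\cT_0$ which occur. Together with \eqref{far}, the above gives $\E(V^2)\le C\,\E(V)+C\,\E(V)^2$. Thus $\P(V>0)\ge1/(2C)$ as soon as $\E(V)\ge1$. Since the series diverges, such a $\cT_0$ can be found outside any given finite set. So with positive probability infinitely many $F_{m,i}$ occur. By continuity of $W$, only finitely many of those which occur can have $t_{m,i}$ in a given bounded interval. The event in question therefore belongs to the tail $\sigma$-field of $W$ and has probability one, and on this event $W_t\ge b(t)$ for an unbounded set of $t$.
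\end{proof}

\begin{proof}[Proof of Proposition \ref{P:dich}]
The function $f(t)=t\wedge t^{1/3}$ satisfies $\int_0^\infty f'(t)^2dt<\infty$. By the Cameron--Martin theorem, the laws of $W+f$ and $W-f$ on $C([0,\infty))$ are equivalent to that of $W$. So Lemma \ref{L:test} applies to these processes too.

If $x\in R$ we get $W_t+t^{1/3}<b_x(t)$ for all large $t$, which gives the first claim. If $x\notin R$ we get $W_t-b_x(t)\ge t^{1/3}$ for an unbounded set of $t$. For such a $t$ let $n=\lfloor t/\ell\rfloor$. By \eqref{bx} we have $b_x(n\ell)\le b_x(t)+\gamma\ell/2$. By Borel--Cantelli, the oscillation of $W$ on $[n\ell,(n+1)\ell]$ is at most $\log n$ for all large $n$. Hence $A_n(x)\ge\exp(\gamma(t^{1/3}-\log n-\gamma\ell/2))\ge n^2$ when $t$ is large.
\end{proof}

\begin{remark}\label{R:ex}
By the same argument, changing $b_x$ by $O(t^{1/3})$ does not affect whether $x\in R$. So if $b_x(t)=\sqrt t\,\psi(t)+O(t^{1/3})$ with $\psi$ increasing to infinity, Kolmogorov's test shows that $x\in R$ if and only if $\int^\infty\psi(t)e^{-\psi(t)^2/2}\,dt/t<\infty$. This gives the claim following \eqref{LIL}. Also, $x\notin R$ whenever $\liminf_{t\to\infty}b_x(t)/\sqrt t<\infty$, because some $N_m(b_x)$ is then infinite.

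These behaviours do occur. Let $k=1$, $[0,1]\subset D$ and $d=\gamma^2/2<1$. For an infinite set $J$ of positive integers, let $\sigma_J$ be the law of $\sum_{j\in J}\eta_j2^{-j}$, where the $\eta_j$ are independent fair bits. Then $\sigma_J(B(x,2^{-n}))\asymp2^{-\#(J\cap[1,n])}$ uniformly on the support. Suppose that $b$ is $c_0$-Lipschitz for large $t$, where $c_0=\min(d,1-d)/(2\gamma)$. The increments of $dn+\gamma b(n\ell)/\ell$ then eventually lie in $[d/2,1]$, so we can choose $J$ with $\#(J\cap[1,n])=dn+\gamma b(n\ell)/\ell+O(1)$. The resulting measure, which we call $\sigma^b$, has $b_x=b+O(1)$ on its support.
\end{remark}

\begin{remark}\label{R:energy}
Even among the measures $\sigma^b$, there is no nonincreasing $f:(0,\infty)\to[0,\infty)$ such that the chaos is nontrivial exactly when $\iint f(|x-y|)\sigma(dx)\sigma(dy)<\infty$. Suppose there were. The choice $b(t)=\sqrt{t\log\log t}$ gives a trivial chaos, hence infinite energy. So $f(e^{-t_j})e^{-dt_j-\gamma b(t_j)}\ge t_j^{-2}$ along some sequence of integers $t_j\to\infty$. Put $y_j=b(t_j)/2$. Then
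$$
\P(\exists t\ge0:\ W_t\ge y_j+c_0|t-t_j|)\le\P(W_{t_j}\ge y_j/2)+2e^{-c_0y_j}\to0,
$$
and after passing to a subsequence these probabilities are summable. Since $W_t/t\to0$, it follows that $W$ eventually stays below $\tilde b(t)=\min_j(y_j+c_0|t-t_j|)$. Thus $\sigma^{\tilde b}$ has a nontrivial chaos. Yet its energy is at least $cf(e^{-t_j})e^{-dt_j-\gamma y_j}\ge ct_j^{-2}e^{\gamma y_j}$ for every $j$, and so is infinite.
\end{remark}

\section{Degeneracy}

We first show that no mass survives outside $R$.

\begin{prop}\label{P:deg}
Let $S\subset D\setminus R$ be a Borel set with $\bar S\subset D$. Then $\mu_\eps(S)\to0$ in probability.
\end{prop}

\begin{proof}
We compare with a cascade. Attach to the dyadic cubes independent centred Gaussian variables $\xi_Q$ of variance $\ell$, and set
$$
Y_n(x)=\sum_{j=1}^n\xi_{Q_j(x)},\qquad e_n(x)=e^{\gamma Y_n(x)-\gamma^2n\ell/2},\qquad T_n=\int_Se_n(x)\sigma(dx).
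$$
For $Q\in\cD_n$, let $e_n(Q)$ be the constant value of $e_n$ on $Q$, and let $\hat Q$ be the union of $Q$ and its $3^k-1$ neighbours. Fix $n_0\ge1$ and consider the good event
$$
G=\{e_n(Q)\sigma(\hat Q)<n^2\text{ for all }n\ge n_0\text{ and all }Q\in\cD_n\}.
$$
Markov's inequality and a union bound give $\P(G^c)\le3^k\sigma(D)\sum_{n\ge n_0}n^{-2}$. Note that $B(x,2^{-n})\subset\hat Q$ when $x\in Q\in\cD_n$. Under the measure $e_N(x)\,d\P$, the sequence $(Y_n(x))_{n\le N}$ has the law of $(W_{n\ell}+\gamma n\ell)_{n\le N}$. Therefore
$$
\E(T_N\mathbf 1_G)\le\int_S\P\big(A_n(x)<n^2\text{ for all }n_0\le n\le N\big)\,\sigma(dx).
$$
This tends to $0$ as $N\to\infty$, by Proposition \ref{P:dich} and dominated convergence. As $n_0$ is arbitrary, $T_N\to0$ in probability.

Let $N$ be such that $2^{-N-1}<\eps\le2^{-N}$. Two points in the same cube of $\cD_j$ are at distance at most $\sqrt k\,2^{-j}$, and $D$ is bounded. So by Lemma \ref{L:cov} there is a constant $\tau$ such that, for small $\eps$ and $x,y\in S$,
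$$
\cov(Y_N(x),Y_N(y))\le-\log(|x-y|\vee2^{-N})+C\le\cov(h_\eps(x),h_\eps(y))+\tau .
$$
By \eqref{kahane}, $\E(e^{-L_\tau\mu_\eps(S)})\ge\E(e^{-T_N})\to1$. The law of $L_\tau>0$ does not depend on $\eps$, so the result follows.
\end{proof}

\section{Uniform integrability}

On $R$ we prove slightly more than uniform integrability, namely that the mass does not concentrate on small cubes. Let $\varphi(u)=u^2/(1+u)$. This function is convex, increasing and Lipschitz on $[0,\infty)$, and
\begin{equation}\label{phi}
u\wedge u^2\le2\varphi(u),\qquad\varphi(\lambda u)\le(\lambda\vee\lambda^2)\varphi(u),\qquad\varphi(u+v)\le2\varphi(u)+2\varphi(v).
\end{equation}

\begin{prop}\label{P:UI}
Let $S\subset R$ be a Borel set with $\bar S\subset D$. Then
\begin{equation}\label{diffuse}
\lim_{p\to\infty}\limsup_{\eps\to0}\sum_{Q\in\cD_p}\E\,\varphi(\mu_\eps(S\cap Q))=0 .
\end{equation}
In particular $\mu_\eps(S)$ is uniformly integrable along any sequence $\eps\to0$.
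\end{prop}

The cascade is less correlated than $h$, so here we need another reference field. We use a standard $\star$-scale invariant one. Fix a smooth, radial, nonnegative definite function $\kappa:\R^k\to[0,1]$ which vanishes outside $B(0,1)$ and has $\kappa(0)=1$. (The normalised self-convolution of a small radial bump will do.) Let $Z_1,Z_2,\ldots$ be independent smooth centred Gaussian fields on $\R^k$ with
$$
\cov(Z_j(x),Z_j(y))=c_j(x-y),\qquad c_j(z)=\int_{(j-1)\ell}^{j\ell}\kappa(e^uz)\,du=c_1(2^{j-1}z).
$$
Thus $0\le c_j\le c_j(0)=\ell$, the function $c_j$ is $C2^j$-Lipschitz, and $c_j(z)=0$ for $|z|\ge2^{1-j}$. Let $X_n=Z_1+\dots+Z_n$. Given a finite measure $\nu$ of bounded support, set $M_0=\nu$ and
\begin{equation}\label{Mn}
M_n(dx)=w_1(x)\cdots w_n(x)\,\nu(dx),\qquad w_j(x)=e^{\gamma Z_j(x)-\gamma^2\ell/2}.
\end{equation}

\begin{lemma}\label{L:spine}
Let $\nu=\sigma|_S$ with $S\subset R$. Then $\sup_{N\ge p}\sum_{Q\in\cD_p}\E\,\varphi(M_N(Q))\to0$ as $p\to\infty$.
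\end{lemma}

\begin{proof}
Let $N\ge p>k$, and let $\P_x$ have density $w_1(x)\cdots w_N(x)$ with respect to $\P$. Since $\varphi(u)\le u(1\wedge u)$,
\begin{equation}\label{rooted}
\sum_{Q\in\cD_p}\E\,\varphi(M_N(Q))\le\int\E_x\big(1\wedge M_N(Q_p(x))\big)\,\nu(dx).
\end{equation}
Fix $x\in S$ and write $\zeta_j=Z_j(x)$. Under $\P_x$, the vector $(\zeta_j)_{j\le N}$ has the law of $(\gamma\ell+W_{j\ell}-W_{(j-1)\ell})_{j\le N}$. The conditional law of the fields given this vector is the same under $\P_x$ as under $\P$. Under that law the fields are independent, and $Z_j(y)$ is Gaussian with mean $\rho_j\zeta_j$ and variance $\ell(1-\rho_j^2)$, where $\rho_j=c_j(x-y)/\ell\in[0,1]$. Hence
\begin{equation}\label{cond}
\E_x\big(M_N(Q_p(x))\,\big|\,\zeta_1,\dots,\zeta_N\big)=\int_{Q_p(x)}\exp\Big(\sum_{j=1}^N\big(\gamma\rho_j\zeta_j-\tfrac12\gamma^2\ell\rho_j^2\big)\Big)\nu(dy).
\end{equation}
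For $y\in Q_p(x)$, let $n$ be the largest integer such that $n\le N$ and $|x-y|<2^{-n}$. Then $n\ge p-k$. We have $1-\rho_j\le C2^{j-n}$ for $j\le n$, and $\rho_j=0$ for $n+2\le j\le N$. So the exponent in \eqref{cond} is at most
$$
\sum_{j=1}^n\big(\gamma\zeta_j-\tfrac12\gamma^2\ell\big)+C\Big(1+\max_{j\le(n+1)\wedge N}|\zeta_j|\Big).
$$
The points $y$ with a given value of $n$ have $\nu$-measure at most $\sigma(B(x,2^{-n}))$. By the conditional Jensen inequality we conclude that $\E_x(1\wedge M_N(Q_p(x)))\le\E(1\wedge\Sigma_p(x))$, where
$$
\Sigma_p(x)=\sum_{n\ge p-k}A_n(x)\exp\Big(C+C\max_{j\le n+1}|W_{j\ell}-W_{(j-1)\ell}|\Big).
$$
This bound does not depend on $N$. The maximum is almost surely $O(\log n)$, and $x\in R$, so the series converges almost surely by Proposition \ref{P:dich}. Thus $\Sigma_p(x)\to0$ almost surely as $p\to\infty$. Dominated convergence in \eqref{rooted} finishes the proof.
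\end{proof}

\begin{proof}[Proof of Proposition \ref{P:UI}]
Let $2^{-N-1}<\eps\le2^{-N}$. Since $\kappa(z)\ge(1-C|z|)_+$, we have $\cov(X_N(x),X_N(y))\ge-\log(|x-y|\vee2^{-N})-C$. By Lemma \ref{L:cov}, the covariance of $h_\eps$ on $S$ is therefore at most that of $X_N$ plus a constant $\tau$. By \eqref{kahane} and \eqref{phi},
$$
\E\,\varphi(\mu_\eps(S\cap Q))\le\E\,\varphi(L_\tau M_N(Q))\le\E(L_\tau+L_\tau^2)\,\E\,\varphi(M_N(Q)),
$$
so \eqref{diffuse} follows from Lemma \ref{L:spine}. Finally, if $n_p$ is the number of cubes of $\cD_p$ which meet $D$, then $(\mu_\eps(S)-n_p)_+\le2\sum_{Q\in\cD_p}\varphi(\mu_\eps(S\cap Q))$. This gives uniform integrability.
\end{proof}

\section{Convergence and uniqueness of the limit}

\begin{prop}\label{P:conv}
Let $S\subset R$ be a Borel set with $\bar S\subset D$. Then $\mu_\eps(S)$ converges in $L^1(\P)$, and the limit does not depend on $\theta$.
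\end{prop}

The proof uses the fact that noise of short range has little effect on a diffuse measure.

\begin{lemma}\label{L:noise}
Let $U_p$ be a centred Gaussian field with covariance $C_1\kappa(2^p(x-y))$. For a finite measure $\nu$ of bounded support, let $\Psi=\sum_{Q\in\cD_p}\varphi(\nu(Q))$. Then $\E|\nu[U_p]-\nu(\R^k)|\le C(\Psi+\sqrt\Psi)$, where $C$ depends only on $C_1$, $\gamma$ and $k$.
\end{lemma}

\begin{proof}
Write the difference as the sum over $Q\in\cD_p$ of the centred variables $\nu|_Q[U_p]-\nu(Q)$. The cubes with $\nu(Q)>1$ contribute at most $2\sum\nu(Q)\le4\Psi$ in $L^1$. Each variable has variance at most $e^{\gamma^2C_1}\nu(Q)^2$, and those of two cubes which are not neighbours are independent. So the sum over the cubes with $\nu(Q)\le1$ has variance at most $2\cdot3^ke^{\gamma^2C_1}\Psi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:conv}]
Fix two mollifiers. An \emph{index} $\alpha$ consists of a choice of one of them and of a scale $|\alpha|<\dist(S,\partial D)$. We write $h_\alpha$ and $\mu_\alpha$ for the corresponding field and measure. We claim that
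$$
\Lambda(\alpha,\beta)=\E\big(e^{-\mu_\alpha(S)-\mu_\beta(S)}\big)
$$
has a limit as $|\alpha|,|\beta|\to0$.

Let $\tilde\sigma$ be the measure on $S\times\{1,2\}$ which equals $\sigma|_S$ on each copy of $S$. Let $H_{\alpha,\beta}$ be the field which equals $h_\alpha$ on the first copy and $h_\beta$ on the second. Then $\mu_\alpha(S)+\mu_\beta(S)=\tilde\sigma[H_{\alpha,\beta}]$. Fix $p\ge1$ and $\tau>0$, and choose $\eta>0$ such that $\kappa(2^pz)\ge1/2$ for $|z|\le\eta$. Let $C_0$ be a constant for which Lemma \ref{L:cov} holds on $\bar S$ for all choices among our two mollifiers. If $|\alpha|,|\beta|$ are small enough in terms of $p$ and $\tau$, and if $|\alpha'|,|\beta'|\le|\alpha|\wedge|\beta|$, then
$$
\cov\big(H_{\alpha,\beta}(x,i),H_{\alpha,\beta}(y,j)\big)\le\cov\big(H_{\alpha',\beta'}(x,i),H_{\alpha',\beta'}(y,j)\big)+\tau+4C_0\kappa(2^p(x-y)).
$$
Indeed, for $|x-y|\le\eta$ this follows from the first part of Lemma \ref{L:cov}, and for $|x-y|\ge\eta$ both covariances are within $\tau/2$ of $K(x,y)$.

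Let $\nu=(\mu_{\alpha'}+\mu_{\beta'})|_S$. Take $L_\tau$ and $U_p$ (with $C_1=4C_0$) independent of each other and of $h$. By \eqref{kahane},
$$
\Lambda(\alpha,\beta)\le\E\big(e^{-L_\tau\nu[U_p]}\big)\le\Lambda(\alpha',\beta')+2\sigma(S)\,\E|L_\tau-1|+\E\big|\nu[U_p]-\nu(S)\big| .
$$
Let $\delta_p$ be the larger of the two values of the $\limsup$ in \eqref{diffuse} given by our two mollifiers. Apply Lemma \ref{L:noise} conditionally on $h$, then \eqref{phi} and Jensen's inequality. Letting $|\alpha'|,|\beta'|\to0$, and afterwards $|\alpha|,|\beta|\to0$, we obtain
$$
\limsup\Lambda\le\liminf\Lambda+2\sigma(S)\,\E|L_\tau-1|+C(\delta_p+\sqrt{\delta_p}).
$$
The claim follows by letting $\tau\to0$ and $p\to\infty$.

Consequently
$$
\E\big((e^{-\mu_\alpha(S)}-e^{-\mu_\beta(S)})^2\big)=\Lambda(\alpha,\alpha)+\Lambda(\beta,\beta)-2\Lambda(\alpha,\beta)\to0 .
$$
The variables $\mu_\alpha(S)$ are tight, since they have mean $\sigma(S)$. Hence they converge in probability as $|\alpha|\to0$, to the same finite limit for both mollifiers. By Proposition \ref{P:UI} the convergence holds in $L^1$.
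\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}; convergence of $\mu_\eps(S)$]
Let $S\subset D$ be any Borel set. For compact $F\subset D$ we have $\E(\mu_\eps(S\setminus F))=\sigma(S\setminus F)$ for all $\eps$, and this can be made arbitrarily small. So by Proposition \ref{P:conv}, $\mu_\eps(S\cap R)$ converges in $L^1$ to a limit $I(S)$ which does not depend on $\theta$. By Proposition \ref{P:deg}, $\mu_\eps(S\setminus R)\to0$ in probability. Thus $\mu_\eps(S)\to I(S)$ in probability and $\E(I(S))=\sigma(S\cap R)$. Since $\E(\mu_\eps(S))=\sigma(S)$, the convergence is in $L^1$ if and only if $\sigma(S\setminus R)=0$.

Clearly $I(S)=0$ almost surely if $\sigma(S\cap R)=0$. If $\sigma(S\cap R)>0$ we use the usual zero-one argument. We may assume that $\bar S\subset D$ and that $\theta$ has a smooth density. The Gaussian space spanned by the $(h,f)$, $f\in C_c^\infty(D)$, is separable, so it has an orthonormal basis of the form $\xi_i=(h,f_i)$ with $f_i\in C_c^\infty(D)$. For each $i$, $\cov(h_\eps(x),\xi_i)$ is bounded uniformly in $x$ and $\eps$. Hence removing from $h_\eps$ its projection on $\xi_1,\dots,\xi_n$ changes $\mu_\eps(S)$ by a factor which is bounded above and below by positive random constants independent of $\eps$. Taking the limit along a sequence for which the convergence is almost sure, we see that up to null sets $\{I(S)=0\}$ is measurable with respect to $(\xi_i)_{i>n}$, for every $n$. This event thus has probability $0$ or $1$, and $\E(I(S))>0$ rules out the latter.
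\end{proof}

\section{Weak convergence}

To complete the proof of Theorem \ref{T:main}, it remains to realise the limits $I(S)$ as a random measure. Approximating uniformly by simple functions, we see that for each bounded Borel $f$ the integral $\int f\,d\mu_\eps$ converges in probability. The limit $I(f)$ is linear in $f$, does not depend on $\theta$, and satisfies $\E|I(f)|\le\int|f|\,d\sigma$.

Fix a countable dense subset of $C(\bar D)$ containing the constant $1$. Every sequence $\eps_n\to0$ has a subsequence along which, almost surely, $\int f\,d\mu_{\eps_n}\to I(f)$ for all $f$ in this set. Along such a subsequence, $\mu_{\eps_n}$ almost surely converges weakly on the compact set $\bar D$ to a random finite measure $\mu$. For each $f\in C(\bar D)$ we have $\int f\,d\mu=I(f)$ almost surely. So $\mu$ depends neither on the subsequence nor on $\theta$, and its intensity measure is at most $\sigma$.

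In particular $\mu(\partial D)=0$ almost surely, and by the portmanteau theorem the weak convergence also holds on $D$. As the sequence $\eps_n$ was arbitrary, $\mu_\eps\to\mu$ in probability. Finally, $f\mapsto\int f\,d\mu$ and $f\mapsto I(f)$ are both contractions from the norm of $L^1(\sigma)$ to that of $L^1(\P)$, and they agree on continuous functions. Hence $\mu(S)=I(S)$ almost surely, for every Borel set $S$. \qed

\section{Almost sure convergence}

We now prove Theorem \ref{T:as}, starting with the reference field $X=\sum_jZ_j$. Assume \eqref{frostman} and set
$$
Z_j^\eps(x)=\int Z_j\,d\theta_{x,\eps},\qquad X^\eps(x)=\sum_{j\ge1}Z_j^\eps(x).
$$
By \eqref{frostman} and the finite range of $c_j$, and by the smoothness of $c_1$,
\begin{equation}\label{Zvar}
\var Z_j^\eps(x)\le C(2^j\eps)^{-a},\qquad\var\big(Z_j^\eps(x)-Z_j^{\eps'}(x')\big)\le C4^j\delta^2,
\end{equation}
where $\delta=|x-x'|+|\eps-\eps'|$. Summing the better of the two bounds over $j$ gives $\var(X^\eps(x)-X^{\eps'}(x'))\le C\delta^{2a/(a+2)}$ for $\eps,\eps'$ bounded away from $0$. Fix $0<\beta<a/(a+2)$. By Kolmogorov's criterion, $X^\eps(x)$ has a version which is locally $\beta$-H\"older in $(x,\eps)\in\R^k\times(0,\infty)$, and we use this version.

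Let $\nu\neq0$ be a finite measure of bounded support. Let $M_n$ be as in \eqref{Mn}, and let $\cF_n$ be the $\sigma$-field generated by $Z_1,\dots,Z_n$. The total mass $m_n=M_n(\R^k)$ is a positive martingale, so it converges almost surely.

\begin{prop}\label{P:as}
Almost surely,
$$
\sum_{n\ge1}\ \sup_{2^{-n-1}\le\eps\le2^{-n}}\big|\nu[X^\eps]-m_n\big|^2<\infty .
$$
In particular $\nu[X^\eps]$ converges almost surely as $\eps\to0$.
\end{prop}

We need two lemmas. The first expresses the finiteness of the quadratic variation of $m_n$.

\begin{lemma}\label{L:q}
Let $q_j=\sum_{Q\in\cD_j}M_j(Q)^2$. Then $\sum_{j\ge0}q_j<\infty$ almost surely.
\end{lemma}

\begin{proof}
Write $\E_j$ for the conditional expectation given $\cF_j$. Conditionally on $\cF_j$, the variable $\xi=\int Z_{j+1}\,dM_j$ is centred Gaussian with variance $v=\iint c_{j+1}(x-y)M_j(dx)M_j(dy)$. There is an integer $r$, independent of $j$, such that $c_{j+1}(x-y)\ge\ell/2$ whenever $x,y$ lie in the same cube of $\cD_{j+r}$. As $c_{j+1}\ge0$, Cauchy--Schwarz gives $v\ge(\ell/2)2^{-kr}q_j$.

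By the Cameron--Martin formula, and since the conditional covariance of $\xi$ and $Z_{j+1}(x)$ has square at most $\ell v$,
$$
\E_j\big((m_{j+1}-m_j)\xi\big)=\gamma v,\qquad\E_j(m_{j+1}\xi^2)\le(1+\gamma^2\ell)m_jv .
$$
Factorising $m_{j+1}-m_j$ as a difference of squares and using Cauchy--Schwarz, we get
\begin{align*}
\gamma^2v^2&\le\E_j\big((\sqrt{m_{j+1}}-\sqrt{m_j})^2\big)\ \E_j\big(2(m_{j+1}+m_j)\xi^2\big)\\
&\le2\sqrt{m_j}\,\big(\sqrt{m_j}-\E_j\sqrt{m_{j+1}}\big)\cdot2(2+\gamma^2\ell)m_jv .
\end{align*}
Thus $q_jm_j^{-3/2}\le C(\sqrt{m_j}-\E_j\sqrt{m_{j+1}})$. The expectations of the right hand sides telescope, so $\E(\sum_jq_jm_j^{-3/2})\le C\sqrt{m_0}$. Since $\sup_jm_j<\infty$ almost surely, the lemma follows.
\end{proof}

The second lemma allows us to insert weights which control the local oscillation of the field. For a constant $C_2$ to be chosen below, set $G_0=0$ and
$$
V_j(x)=C_2\Big(1+2^{-j}\sup_{\bar B(x,2^{-j})}|\nabla Z_j|\Big),\qquad G_j(x)=\sum_{i=1}^j2^{i-j}V_i(x).
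$$
By scaling and stationarity, the law of $(V_j(x),w_j(x))$ depends neither on $j$ nor on $x$. By Fernique's theorem $V_j(x)$ has a Gaussian tail.

\begin{lemma}\label{L:qhat}
Let $\hat q_j=\sum_{Q\in\cD_j}\big(\int_Qe^{G_j}dM_j\big)^2$. Then $\sum_{j\ge0}\hat q_j<\infty$ almost surely.
\end{lemma}

\begin{proof}
Since $\sum_{l\ge0}2^{-l/2}<4$, we have $G_j\le4\max_{0\le l<j}2^{-l/2}V_{j-l}$. Distinguishing whether or not this maximum exceeds $1$, we obtain
$$
e^{G_j}\le e^4+\sum_{l=0}^{j-1}\Phi_l(V_{j-l}),\qquad\text{where }\Phi_l(v)=e^{4v}\indic{v>2^{l/2}}.
$$
For $i,l\ge0$ let $r_{i,l}=\sum_{Q\in\cD_i}\big(\int_Q\Phi_l(V_{i+1})\,dM_{i+l+1}\big)^2$. We use the inequality $(\sum_ly_l)^2\le2\sum_l2^ly_l^2$, and the fact that a sum of squared masses increases when the partition is made coarser. This gives
\begin{equation}\label{qhat}
\hat q_j\le2e^8q_j+4\sum_{l=0}^{j-1}2^l\,r_{j-l-1,\,l}.
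\end{equation}
By Minkowski's inequality, the independence of the fields $Z_j$, and the Gaussian tail of $V_1(0)$,
$$
\E_i(r_{i,l})\le q_i\,\E\big(\Phi_l(V_1(0))^2w_1(0)^2\big)\,2^{\gamma^2l}\le Ce^{-c2^l}q_i .
$$
For $\lambda>0$, the variable $\chi_i=\indic{q_0+\dots+q_i\le\lambda}$ is $\cF_i$-measurable and $\sum_i\chi_iq_i\le\lambda$. Hence $\E(\sum_{i,l}2^l\chi_ir_{i,l})\le C\lambda$. So $\sum_{i,l}2^lr_{i,l}$ is almost surely finite on the event $\{\sum_iq_i\le\lambda\}$. Letting $\lambda\to\infty$, we conclude by Lemma \ref{L:q} and \eqref{qhat}.
\end{proof}

To deal with the supremum over $\eps$, we write $\eps=u2^{-n}$ and work with functions of $u\in[1/2,1]$. Let $\|f\|$ be the sum of the supremum norm and the $\beta$-H\"older seminorm of such a function. This norm is submultiplicative, so $\|e^f-1\|\le e^{\|f\|}-1$. Suppose that $d_1,\dots,d_N$ are random functions, adapted to some filtration, such that $(d_i(u))_i$ is a sequence of martingale differences for each $u$. Then
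\begin{equation}\label{type}
\E\Big(\sup_u\Big|\sum_id_i(u)\Big|^2\Big)\le C\sum_i\E\big(\|d_i\|^2\big),
\end{equation}
where $C$ depends only on $\beta$. To see this, choose $p\ge2$ and $\beta'$ with $1/p<\beta'<\beta$, and let
$$
\|f\|_*^p=\int|f(u)|^pdu+\iint\frac{|f(u)-f(u')|^p}{|u-u'|^{1+\beta'p}}\,du\,du' .
$$
We have $\|f\|_*\le C\|f\|$, and $\sup|f|\le C\|f\|_*$ by the Sobolev embedding. Moreover $\|f\|_*$ is the norm of a linear image of $f$ in an $L^p$ space, and martingale differences with values in $L^p$, $p\ge2$, satisfy $\E\|\sum_id_i\|_{L^p}^2\le(p-1)\sum_i\E\|d_i\|_{L^p}^2$ (see \cite[Section 2]{Pinelis}). This proves \eqref{type}.

\begin{proof}[Proof of Proposition \ref{P:as}]
Fix $n\ge1$ and let $\eps=u2^{-n}$. For $x\in\R^k$ and $0\le j\le n$, define the following functions of $u$:
\begin{align*}
\Delta_j(x)&=\sum_{i=1}^j\Big(\gamma\big(Z_i^\eps(x)-Z_i(x)\big)-\frac{\gamma^2}2\big(\var Z_i^\eps(x)-\ell\big)\Big),\\
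T(x)&=\sum_{i>n}\Big(\gamma Z_i^\eps(x)-\frac{\gamma^2}2\var Z_i^\eps(x)\Big).
\end{align*}
Since $\var Z_i^\eps(x)=\iint c_i(\eps(z-z'))\theta(dz)\theta(dz')$ and $c_i$ is $C2^i$-Lipschitz, both the supremum and the Lipschitz constant in $u$ of the $i$th term of $\Delta_j(x)$ are at most $C2^{-n}\sup_{\bar B(x,2^{-n})}|\nabla Z_i|+C2^{i-n}$. So we can choose $C_2$, depending only on $\gamma$ and $\kappa$, such that $\|\Delta_j(x)\|\le2^{j-n}G_j(x)$. By convexity of the exponential,
\begin{equation}\label{Delta}
\|e^{\Delta_j(x)}-1\|\le2^{j-n}e^{G_j(x)} .
\end{equation}
By scaling, $T(x)$ has the law of $u\mapsto\gamma X^u(0)-\frac{\gamma^2}2\var X^u(0)$. Thus, by Fernique's theorem, $\|T(x)\|$ has a Gaussian tail, and its law depends neither on $n$ nor on $x$.

Now $\nu[X^\eps]=\int e^{\Delta_n+T}dM_n$, and so by telescoping
\begin{equation}\label{telescope}
\nu[X^\eps]-m_n=\sum_{j=0}^n\sum_{Q\in\cD_j}d_{j,Q},\qquad d_{j,Q}=\int_Qf_j\,dM_j,
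\end{equation}
where
$$
f_j=(e^{\Delta_{j+1}}-1)w_{j+1}-(e^{\Delta_j}-1)\quad(j<n),\qquad f_n=e^{\Delta_n}(e^T-1).
$$
For each $x$ and $u$ we have $\E_j(f_j(x))=0$. By \eqref{Delta} and the inequality $G_{j+1}\le G_j+V_{j+1}$,
$$
\|f_j(x)\|\le2^{j+1-n}e^{G_j(x)}\,\Xi_j(x),
$$
where $\Xi_j=e^{V_{j+1}}w_{j+1}+1$ for $j<n$, and $\Xi_n=e^{\|T\|}$. In both cases $\Xi_j(x)$ is independent of $\cF_j$, and its second moment is bounded uniformly in $j$, $n$ and $x$. Minkowski's inequality yields
\begin{equation}\label{dbound}
\sum_{Q\in\cD_j}\E_j\big(\|d_{j,Q}\|^2\big)\le C4^{j-n}\hat q_j .
\end{equation}

Given $\cF_j$, the function $d_{j,Q}$ is determined by the restrictions of the fields $(Z_i)_{i>j}$ to the closed $2^{-j}$-neighbourhood of $Q$. These fields have range of dependence at most $2^{-j}$. Split each $\cD_j$ into $4^k$ classes according to the residues modulo $4$ of the integer coordinates of the cubes. Within a class, the $d_{j,Q}$ are conditionally independent and centred given $\cF_j$. Also $d_{j,Q}$ is $\cF_{j+1}$-measurable when $j<n$.

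Fix $\lambda>0$ and let $\chi_j=\indic{\hat q_0+\dots+\hat q_j\le\lambda}$, which is $\cF_j$-measurable and does not depend on $n$. For each of the $4^k$ residues, list the finitely many corresponding functions $\chi_jd_{j,Q}$ with $\nu(Q)>0$ in order of increasing $j$. By the previous paragraph they are martingale differences, where before each term of level $j$ we condition on $\cF_j$ and on the earlier terms. Applying \eqref{type} to each residue, and then \eqref{dbound}, we get
$$
\E\Big(\sup_u\Big|\sum_{j=0}^n\chi_j\sum_{Q\in\cD_j}d_{j,Q}\Big|^2\Big)\le C\sum_{j=0}^n4^{j-n}\,\E(\chi_j\hat q_j).
$$
The sum of the right hand side over all $n$ is at most $C\,\E(\sum_j\chi_j\hat q_j)\le C\lambda$. On the event $\{\sum_j\hat q_j\le\lambda\}$ all the $\chi_j$ equal $1$, so by \eqref{telescope} the series in the proposition is almost surely finite on this event. By Lemma \ref{L:qhat}, the probability of this event tends to $1$ as $\lambda\to\infty$.
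\end{proof}

To pass from $X$ to $h$ we use the following result of Junnila, Saksman and Webb \cite[Theorem A]{JSW}. Suppose that two centred Gaussian fields are random elements of $H^r_{\mathrm{loc}}(D)$ for some $r\in\R$, that their covariance kernels are locally integrable, and that the difference of the kernels lies in $H^s_{\mathrm{loc}}(D\times D)$ for some $s>k$. Then for any subdomain $D'$ with $\bar{D'}\subset D$, the fields can be coupled so that their difference on $D'$ is almost surely a H\"older continuous function.

\begin{proof}[Proof of Theorem \ref{T:as}]
Since $\kappa$ is radial, the covariance of $X$ at $z=x-y$ is
$$
\int_0^\infty\kappa(e^uz)\,du=\log(1/|z|)+g_X(z),\qquad g_X(z)=\text{const}+\int_0^1\frac{1-\kappa(uz)}{u}\,du,
$$
and $g_X$ is smooth on $\R^k$. Both $h$ and $X$ can be realised in $H^{-1}_{\mathrm{loc}}(D)$ (see \cite[Section 2.1]{JSW}). So given a subdomain $D'$ with $\bar S\subset D'$ and $\bar{D'}\subset D$, there is a coupling in which $h=X+\Gamma$ on $D'$, with $\Gamma$ continuous. Whenever $\bar B(x,\eps)\subset D'$, we then have almost surely
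\begin{equation}\label{couple}
h_\eps(x)=X^\eps(x)+\int\Gamma\,d\theta_{x,\eps}.
\end{equation}
Indeed, this holds with $\theta_{x,\eps}$ replaced by its convolution with a smooth approximate identity, and the terms involving $h$ and $X$ converge in $L^2(\P)$ because $\theta$ has finite logarithmic energy. The right hand side of \eqref{couple} is jointly continuous. Letting $D'$ exhaust $D$, we obtain the continuous version in the statement. Almost sure convergence depends only on the law of this continuous process, so we may prove it in the coupling.

By \eqref{couple}, for small $\eps$ we have on $S$
$$
\mu_\eps(dx)=e^{\psi_\eps(x)}\mu^X_\eps(dx),\qquad\mu_\eps^X(dx)=e^{\gamma X^\eps(x)-\frac{\gamma^2}2\var X^\eps(x)}\mathbf 1_S(x)\sigma(dx),
$$
where $\psi_\eps$ converges uniformly on $\bar S$ to the continuous function $\gamma\Gamma(x)-\frac{\gamma^2}2(g(x,x)-g_X(0))$. Apply Proposition \ref{P:as} to $\nu=f\mathbf 1_S\sigma$, where $f$ ranges over a countable dense set of nonnegative continuous functions on $\bar S$ which contains the constant $1$. It follows that almost surely $\mu_\eps^X$ converges weakly on $\bar S$. Hence, almost surely, $\int_Sf\,d\mu_\eps$ converges for all $f\in C(\bar S)$.

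Taking $f=1$ shows that $\mu_\eps(S)$ converges almost surely, and by Theorem \ref{T:main} the limit is $\mu(S)$. Taking for $S$ a sequence of compact sets whose interiors exhaust $D$, and identifying the limit by Theorem \ref{T:main} again, gives the last statement.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BJ} J.~Barral and X.~Jin. On the action of multiplicative cascades on measures. \emph{Int. Math. Res. Not.} (2022). arXiv:2006.12082.

\bibitem{Ber} N.~Berestycki. An elementary approach to Gaussian multiplicative chaos. \emph{Electron. Commun. Probab.} 22 (2017).

\bibitem{BK} J.~D.~Biggins and A.~E.~Kyprianou. Measure change in multitype branching. \emph{Adv. Appl. Probab.} 36 (2004).

\bibitem{DS} B.~Duplantier and S.~Sheffield. Liouville quantum gravity and KPZ. \emph{Invent. Math.} 185 (2011).

\bibitem{EG} L.~C.~Evans and R.~F.~Gariepy. Wiener's criterion for the heat equation. \emph{Arch. Rational Mech. Anal.} 78 (1982).

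\bibitem{IM} K.~It\^o and H.~P.~McKean. \emph{Diffusion Processes and their Sample Paths}. Springer, 1965.

\bibitem{JS} J.~Junnila and E.~Saksman. Uniqueness of critical Gaussian chaos. \emph{Electron. J. Probab.} 22 (2017).

\bibitem{JSW} J.~Junnila, E.~Saksman and C.~Webb. Decompositions of log-correlated fields with applications. \emph{Ann. Appl. Probab.} 29 (2019). arXiv:1808.06838.

\bibitem{Kahane} J.-P.~Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} 9 (1985).

\bibitem{Kahane87} J.-P.~Kahane. Positive martingales and random measures. \emph{Chinese Ann. Math. Ser. B} 8 (1987).

\bibitem{KP} J.-P.~Kahane and J.~Peyri\`ere. Sur certaines martingales de Benoit Mandelbrot. \emph{Adv. Math.} 22 (1976).

\bibitem{KLM} D.~Khoshnevisan, D.~A.~Levin and P.~J.~M\'endez-Hern\'andez. Capacities in Wiener space, quasi-sure lower functions, and Kolmogorov's $\eps$-entropy. \emph{Stochastic Process. Appl.} 118 (2008).

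\bibitem{Lacoin} H.~Lacoin. Critical Gaussian multiplicative chaos for singular measures. arXiv:2304.05781.

\bibitem{Lyons} R.~Lyons. A simple path to Biggins' martingale convergence for branching random walk. In \emph{Classical and Modern Branching Processes}, Springer, 1997.

\bibitem{Pinelis} I.~Pinelis. Optimum bounds for the distributions of martingales in Banach spaces. \emph{Ann. Probab.} 22 (1994).

\bibitem{RV} R.~Robert and V.~Vargas. Gaussian multiplicative chaos revisited. \emph{Ann. Probab.} 38 (2010).

\bibitem{Shamov} A.~Shamov. On Gaussian multiplicative chaos. \emph{J. Funct. Anal.} 270 (2016).

\bibitem{SW} S.~Sheffield and M.~Wang. Field-measure correspondence in Liouville quantum gravity almost surely commutes with all conformal maps simultaneously. arXiv:1605.06171.

\bibitem{WW} E.~C.~Waymire and S.~C.~Williams. A cascade decomposition theory with applications to Markov and exchangeable cascades. \emph{Trans. Amer. Math. Soc.} 348 (1996).

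\end{thebibliography}

\end{document}
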